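\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{thm-restate}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\mor}{m_{\mathrm{or}}}
\newcommand{\midbin}{\binom{n}{\lfloor n/2\rfloor}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title{Enumerating oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The logarithm of the number of matroids on $n$ elements is known up to a factor of~2. We show that for oriented matroids the corresponding question has an asymptotically exact answer. The binary logarithm of the number of oriented matroids on $n$ elements is $\frac{\log 3+o(1)}{n}\midbin$. For uniform oriented matroids, and for orientable matroids, it is $\frac{1+o(1)}{n}\midbin$.

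The main step is a packing bound for pseudohyperplane arrangements of large dimension. It implies that an oriented matroid of rank $r$ has at most $\frac{1+o(1)}{n}\binom nr$ circuit-hyperplanes, which is best possible in every rank. We combine this bound with a short description of oriented matroids.
\end{abstract}

\maketitle

\section{Introduction}

Oriented matroids record the combinatorial types of arrangements of pseudohyperplanes, and the problem of counting them has mostly been studied in fixed rank. For fixed $r\ge3$ there are $2^{\Theta(n^{r-1})}$ oriented matroids of rank $r$ on $n$ elements~\cite[Section~7.4]{BLSWZ}. The constant in the exponent is unknown even for $r=3$, where it has been investigated by Knuth~\cite{Knuth1992}, by Felsner and Valtr~\cite{FelsnerValtr}, and by many others. Goodman and Pollack~\cite{GP1986} and Alon~\cite{Alon} showed that the realisable ones are far fewer.

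When all ranks are counted together, the main contribution comes from $r\approx n/2$. For the number $m(n)$ of matroids on $[n]$, the known bounds are\footnote{All logarithms have base 2.}
\begin{equation}\label{eq:matroids}
	\frac1n\midbin\le\log m(n)\le\frac{2+o(1)}{n}\midbin .
\end{equation}
The lower bound combines an idea of Knuth~\cite{Knuth1974} with the codes of Graham and Sloane~\cite{GrahamSloane}. The upper bound is due to Bansal, Pendavingh, and van der Pol~\cite{BPvdP2015}. The same factor~2 separates the classical bounds on the largest number of circuit-hyperplanes of a matroid of rank $n/2$, which is the largest size of a constant weight code of distance~4.

For oriented matroids, an upper bound of the same order follows by applying the entropy argument of~\cite{BPvdP2014} to the bounds in rank~3. As far as we know, the leading constant has not been determined before. We determine it in this paper, by showing that in the presence of an orientation the Graham--Sloane codes are asymptotically optimal.

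\subsection{Results}

We write $\vec m(n)$, $\vec u(n)$, and $\mor(n)$ for the numbers of oriented matroids, uniform oriented matroids, and orientable matroids on $[n]$.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
	As $n\to\infty$,
	\begin{equation*}
		\log\vec m(n)\sim\frac{\log3}{n}\midbin
		\qquad\text{and}\qquad
		\log\vec u(n)\sim\log\mor(n)\sim\frac1n\midbin .
	\end{equation*}
\end{restatable}

For the number $\vec u(n,r)$ of uniform oriented matroids of rank $r$, the argument applies in all linear ranks.

\begin{restatable}{theorem}{thmrank}\label{thm:rank}
	Fix $\kappa>0$. Uniformly for $\kappa n\le r\le(1-\kappa)n$, we have $\log\vec u(n,r)\sim\frac1n\binom nr$ as $n\to\infty$.
\end{restatable}

Both results rest on a robust version of the following extremal statement.

\begin{restatable}{theorem}{thmorchard}\label{thm:orchard}
	Uniformly for $0<r<n$, the largest number of circuit-hyperplanes of an oriented matroid of rank $r$ on $n$ elements is $\frac{1+o(1)}{n}\binom nr$ as $n\to\infty$.
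\end{restatable}

This is a high-dimensional form of the orchard problem~\cite{BGS}. For real point sets in fixed dimension, that problem was solved for large $n$ by Green and Tao~\cite{GreenTao} in the plane, and by Lin and Swanepoel~\cite{LinSwanepoel} in higher dimensions under a general position hypothesis. Their proofs place the points on an algebraic curve. Theorem~\ref{thm:orchard} has no realisability hypothesis, and its content lies in the linear ranks, where double counting only gives $\binom nr/(\max\{r,n-r\}+1)$.

\subsection{Remainder of the paper}

Section~\ref{sec:prelim} contains notation and the lower bounds. In Section~\ref{sec:parallel} we show that near a typical vertex of a pseudoline arrangement, the pseudolines fall into parallel classes. In Section~\ref{sec:layered} we study vertices around which almost all planes have exactly three such classes, and show that they lie in many triangles of a special kind. These triangles give the packing bound in Section~\ref{sec:packing}, where Theorem~\ref{thm:orchard} is proved. Theorems~\ref{thm:main} and~\ref{thm:rank} are proved in Section~\ref{sec:encoding}, and Section~\ref{sec:closing} lists some remaining questions.

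\section{Preliminaries}\label{sec:prelim}

\subsection{Chirotopes}

Throughout, $E=[n]$, $s=n-r$, and $N=\binom nr$. We write $X+e$ and $X-e$ for adding and removing an element. Two $r$-sets are {\em neighbours} if they share $r-1$ elements, and degrees and stable sets refer to the resulting Johnson graph. By a {\em clique} we mean the family of $r$-sets that contain a given $(r-1)$-set, or that lie in a given $(r+1)$-set.

Our reference for oriented matroids is~\cite{BLSWZ}. By~\cite[Theorem~3.6.2]{BLSWZ}, an alternating map $\chi\colon E^r\to\{-1,0,1\}$ is a {\em chirotope} if and only if its support consists of the bases of a matroid and, for every $(r-2)$-tuple $K$ and all $a,b,e,f$, the numbers
\begin{equation}\label{eq:GP}
	\chi(Kab)\chi(Kef),\qquad-\chi(Kae)\chi(Kbf),\qquad\chi(Kaf)\chi(Kbe)
\end{equation}
are all zero or include both signs. An oriented matroid is a pair $\pm\chi$, and it is {\em uniform} if every $r$-set is a basis. For an $r$-set $Y$, we write $\chi(Y)$ for the value on the increasing ordering of $Y$.

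Every chirotope $\chi$ has a {\em perturbation}, that is, a uniform chirotope $\chi'$ that agrees with $\chi$ on the bases of $\chi$. To obtain one, replace each element $e$ in turn by a lexicographic extension that starts with $e^+$ and continues with a basis~\cite[Section~7.2]{BLSWZ}.

To each $r$-set $Y$ we attach a matrix $A_Y$ with rows $Y$ and columns $E\setminus Y$. The entry $A_Y(a,e)$ is the value of $\chi$ on the increasing ordering of $Y$ with $a$ replaced by $e$. Thus the entries correspond to the neighbours of $Y$, and each row or column lies in a clique. From~\eqref{eq:GP} we read off two rules.
\begin{enumerate}[(M1)]
	\item If $\chi(Y)=0$, then $A_Y(a,e)A_Y(b,f)=A_Y(a,f)A_Y(b,e)$ for all $a,b,e,f$.
	\item If the four entries in rows $a,b$ and columns $e,f$ have product $-1$, then these entries and $\chi(Y-a-b+e+f)$ determine $\chi(Y)$.
\end{enumerate}

\subsection{Vertices, lines, and planes}

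Let $\chi$ be uniform. We call the $(r-1)$-sets {\em vertices}, the $(r-2)$-sets {\em lines}, and the $(r-3)$-sets {\em planes}.

The contraction of a line $K$ has rank 2, and so it arranges $E\setminus K$ in a cycle. The element $e$ marks the position of the vertex $K+e$, and distances on $K$ are measured along this cycle. The two arcs between $a$ and $b$ are distinguished by the sign of $\chi(Kae)\chi(Kbe)$. A pair $\{a,b\}$ in an $r$-set $Y$ is {\em tight} if $a$ and $b$ are consecutive on the line $Y-a-b$. Equivalently, rows $a$ and $b$ of $A_Y$ are equal up to sign.

The contraction of a plane $J$ is a simple arrangement of pseudolines in the projective plane, indexed by $E\setminus J$. Its pseudoline $e$ is the line $J+e$, and the crossing $e\cap f$ is the vertex $J+e+f$. Such an arrangement can be drawn as a wiring diagram~\cite{Goodman}, and any arrangement of at most eight pseudolines is stretchable~\cite{GP1980}.

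Any pseudoline that crosses the boundary of a triangle formed by three others crosses exactly two of its sides. In particular, if two sides have lengths at most $L$, then the third has length at most $2L$. We refer to these facts as the {\em triangle rule}.

\subsection{A lower bound on the number of oriented matroids}

The next lemma orients the codes of~\cite{GrahamSloane}. It uses the familiar configuration of a finite cyclic group on a curve, as in~\cite{BGS,LinSwanepoel}.

\begin{lemma}\label{lem:lower}
	For $0<r<n$, there is a stable set $R$ with $|R|\ge N/n$, and a choice of nonzero signs for the $r$-sets outside $R$, such that every extension of these signs by values in $\{-1,0,1\}$ on $R$ is a chirotope.
\end{lemma}

\begin{proof}
	Choose $k$ such that $R=\{Y:\sum_{e\in Y}e\equiv k\pmod n\}$ has at least $N/n$ members. This family is stable. Put $\theta_e=\pi(e-k/r)/n$ and
	\begin{equation*}
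		p(e_1,\dots,e_r)=\sin\Bigl(\sum_i\theta_{e_i}\Bigr)\prod_{i<j}\sin(\theta_{e_j}-\theta_{e_i}).
	\end{equation*}
	Then $p$ is alternating, and the $r$-sets on which it vanishes are those in $R$. Fix $K$, and let $x_a=\cos(2\theta_a+\sum_{e\in K}\theta_e)$. We have $p(Kab)=Cw_aw_b(x_a-x_b)$, where $C$ depends only on $K$, and $w_a$ only on $K$ and $a$. Hence the three products in~\eqref{eq:GP}, formed with $p$, have sum zero. For distinct $a,b,e,f\notin K$ at most one of them vanishes, as $R$ is stable. So two of them are nonzero and of opposite signs, and these two involve no member of $R$. Finally, every subfamily of $R$ is the family of nonbases of a sparse paving matroid. Thus the signs of $p$ have the required property.
\end{proof}

\subsection{Ultraproducts}

In Sections~\ref{sec:layered} and~\ref{sec:packing} we work in an ultraproduct of uniform chirotopes with $n\to\infty$; see~\cite{ElekSzegedy} for this method. The word {\em finite} then means bounded by an ordinary integer. An {\em internal} set, which is an ultraproduct of finite sets, carries a complete probability measure, the Loeb measure, induced by counting. Each measurable set has internal subsets of almost the same measure, and Fubini's theorem holds. The sets we use are obtained from internal sets by countable Boolean operations and by conditions on the measures of sections, so they are measurable.

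We will also compare different sets by dividing their cardinalities by one common number. With this normalisation, an injective map that agrees with an internal map on each of countably many measurable pieces preserves measure. We call this fact {\em transport}.

\section{Parallel pseudolines}\label{sec:parallel}

The vertices and edges of a simple pseudoline arrangement form a 4-regular graph, and in this section distances are taken in that graph. The lemma below is related to known bounds on the number of touchings among curves~\cite{PRT}. Its proof uses a partition along levels, as in~\cite[Section~4.7]{Matousek}, and the argument of Alon and Gy\H{o}ri~\cite{AlonGyori} for counting low vertices.

\begin{lemma}\label{lem:planar}
	Let $m\ge M\ge1$. In a simple arrangement of $m$ pseudolines, call a vertex $a\cap b$ bad if some pseudoline $f\ne a,b$ has a vertex within distance $L$ of it, while both $f\cap a$ and $f\cap b$ are at distance more than $2M$ from it. There are $O_L(m^2M^{-1/5})$ bad vertices.
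\end{lemma}

\begin{proof}
	Draw a wiring diagram with $m$ horizontal tracks. For some residue modulo $M$, the gaps between tracks whose index has that residue contain at most $m^2/M$ crossings. Cut along these gaps. Then cut the strips vertically into $O(m^2/M^2)$ boxes, each with at most $M$ crossings on its horizontal sides, and shrink the boxes slightly. In each box the wires form at most $2M$ {\em chords}, any two of which cross at most once.

	For all but $O_L(m^2/M)$ vertices, every path of length $L$ from the vertex stays inside one box. If such a vertex is bad, then it is within distance $L$ of a chord that is disjoint from both chords through the vertex. It suffices to show that each box contains $O_L(M^{9/5})$ vertices of this kind. From now on we work in one box.

	Let $\mathcal A$ be a family of chords and $z$ a point on none of them. The {\em level} of a point is the number of members of $\mathcal A$ that separate it from $z$. We claim that
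	\begin{equation}\label{eq:level}
		\text{each chord has at most $2L+6$ crossings with members of $\mathcal A$ at level at most $L+2$.}
	\end{equation}
	Indeed, traverse the chord. At the $i$-th crossing at which we leave the side containing $z$, the level is at least $i-1$. The remaining crossings are handled by traversing the chord backwards.

	Call two chords a {\em near miss} if they are disjoint and have vertices within distance $L$ of each other. A path of length $L$ meets at most $L+2$ chords. Fix a chord $f$, and apply~\eqref{eq:level} to the family $\mathcal A$ of its near misses, with $z\in f$. This shows that $f$ accounts for $O_L(|\mathcal A|)$ bad vertices. So it remains to show that there are $O_L(M^{9/5})$ near misses.

	Divide the boundary of the box into $t$ arcs, each containing $O(M/t)$ ends of chords, and let the {\em type} of a chord be the pair of arcs containing its ends. Only $O(M^2/t)$ pairs of chords have an arc in common. For two types $\mathcal A$ and $\mathcal F$ with no common arc, either all pairs cross or none do. In the second case, take $z$ in an arc of $\mathcal F$. Every vertex within distance $L$ of a chord of type $\mathcal F$ has level at most $L+2$. By~\eqref{eq:level}, only $O_L(M)$ such vertices lie on chords of type $\mathcal A$, and each gives $O_L(1)$ near misses. The total number of near misses is therefore $O_L(M^2/t+t^4M)$. Take $t=\lceil M^{1/5}\rceil$.
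\end{proof}

\section{Layered vertices}\label{sec:layered}

In this section we fix an ultraproduct of uniform chirotopes in which $r/s\to\lambda\in(0,\infty)$.

\subsection{Popular and private elements}

A {\em flag} is a pair $(V,c)$, where $V$ is a vertex and $c\in V$. We call the line $V-c$ the {\em axis} $c$ of $V$. An element $e\notin V$ is {\em near} on this axis if its distance from $c$ is finite. By transport, if a set of flags is null, then for almost every $(V,c)$ it contains none of the flags $(V-c+e,e)$ with $e$ near.

For distinct $c,d\in V$, let $\Pi(V,c,d)$ be the arrangement in the plane $V-c-d$. In it $V=c\cap d$, the axis $c$ is the pseudoline $d$, and the axis $d$ is the pseudoline $c$. A vertex of $\Pi(V,c,d)$ is {\em local} if its graph distance from $V$ is finite, and a pseudoline is local if it has a local vertex. Two local vertices on one pseudoline are at finite distance along it, since a finite path meets only finitely many pseudolines. Two local pseudolines are {\em parallel} if they are equal or their crossing is not local.

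We regard some pseudoline that is not local as the line at infinity. Then each local pseudoline has two sides, and the local vertices of any other pseudoline parallel to it all lie on one side.

\begin{lemma}\label{lem:classes}
	For almost every $(V,c,d)$, parallelism is an equivalence relation. Moreover, if there are exactly three classes, then along each local pseudoline both other classes are crossed infinitely often in each direction.
\end{lemma}

\begin{proof}
	If transitivity fails, then for some $L$ there is a local vertex that is bad for every finite $M$. Such vertices form a null set by Lemma~\ref{lem:planar}, and the graph has bounded degree. This proves the first statement. If there are three classes, then at most four of the infinitely many local vertices of a pseudoline are its first or last crossing with a class. By transport along the pseudoline, such crossings form a null set as well.
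\end{proof}

By considering sides, we see that a parallel class has a linear order, unique up to reversal, in which every other local pseudoline crosses it. A local vertex that is not on the class has a definite position in this order.

An element is {\em popular} at $V$ if it is near on a set of axes of positive measure. The set $P(V)$ of popular elements is countable, because
\begin{equation}\label{eq:popular}
	\text{at most $2L^2$ elements are within distance $L$ of $V$ on at least $r/L$ axes.}
\end{equation}
An element that is near on an axis but not popular is {\em private} on that axis. By Fubini's theorem, for almost all $(c,d)$, every element that is near on both axes $c$ and $d$ is popular.

We call $V$ {\em layered} if $P(V)\neq\emptyset$ and, for almost all $(c,d)$, the members of $P(V)$ are local in $\Pi(V,c,d)$, parallel to each other, and parallel to neither $c$ nor $d$. For almost every $(V,c,d)$ with $V$ layered, there are then exactly three classes: $P(V)$, the class $[c]$, and the class $[d]$. The class $[c]$ consists of $c$ and the private elements of the axis $c$.

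It follows that almost all axes of $V$ cross $P(V)$ in the same order, up to reversal, and with $V$ in the same position. An {\em orientation} of $V$ is a choice of one of the two orders. It gives almost every axis an upward direction. From now on layered vertices come with an orientation, each of the two having half the weight. By Lemma~\ref{lem:classes}, we can list $c$ and the private elements of its axis in upward order as
\begin{equation*}
	\dots,c_{-2},\ c_{-1},\ c_0=c,\ c_1,\ c_2,\dots
\end{equation*}
We call this the {\em chain} of $c$ at $V$.

\begin{lemma}\label{lem:persist}
	The following hold for almost every flag $(V,c)$ with $V$ layered.
	\begin{enumerate}[(i)]
		\item For each $j$, the vertex $V'=V-c+c_j$ is layered, and $P(V')=P(V)$ with the same order. If $V'$ is oriented by this order, then almost every $d$ has the same chain at $V'$ as at $V$.
		\item For each $u\in P(V)$, the set $P(V-c+u)$ contains every $c_j$, and no member of $P(V)$.
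	\end{enumerate}
\end{lemma}

\begin{proof}
	For (ii), the axis $d$ of $V-c+u$ is the pseudoline $u$ of $\Pi(V,c,d)$. For almost every $d$, it is crossed locally by $[c]$ and not by $P(V)$.

	For (i), let $g=c_j\neq c$. The axis $d$ of $V'$ is the pseudoline $g$ of $\Pi(V,c,d)$. For almost every $d$, it is crossed locally by exactly $P(V)$ and $[d]$, each in its linear order. An element that lies in $[d]$ for a set of $d$ of positive measure would be popular at $V$, which is impossible. So $P(V')=P(V)$.

	We check that upward motion along $c$ and along $g$ traverses $[d]$ in the same direction. Fix $u\in P(V)$. If $h\in[d]$, and $h\cap c$ and $h\cap g$ are on opposite sides of $u$, then $h$ crosses the finite segment of $u$ between $c$ and $g$. So this happens for finitely many $h$ only. Hence the end of $[d]$ that lies above $u$ on $c$ also lies above $u$ on $g$.

	It remains to show that distinct $u,v\in P(V)$ are parallel in $\Pi(V',d,d')$ for almost all $(d,d')$. Let $J=V-c-d-d'$, and consider $\Pi(V-c+u,d,d')$, which is the plane $J+u$. By transport, we may assume that parallelism is transitive there. Its pseudoline $d$ is the line $J+u+d$, which is also the pseudoline $u$ of $\Pi(V,c,d')$. So it is crossed locally by $g$, but not by $v$. The same holds for its pseudoline $d'$. If $u$ and $v$ crossed locally in $\Pi(V',d,d')$, then $v$ would be at finite distance from $d$ on the line $J+u+g$. Then $v$ would be local in the plane $J+u$, and parallel to both $d$ and $d'$, a contradiction.
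\end{proof}

By (i) and transport, the shift $S(V,c)=(V-c+c_1,c_1)$ is an invertible measure-preserving map on the flags of layered vertices, up to null sets.

\subsection{Thin vertices}

Let $T_L(V,y)$ be the number of axes of $V$ on which $y$ is within distance $L$ of $V$. Then $\sum_yT_L(V,y)=2L(r-1)$. A layered vertex $V$ is {\em thin} if, for almost every $c$, the number $T_L(V,c_j)$ is finite for all $j\ne0$ and all finite $L$. This is equivalent to the following condition:
\begin{equation}\label{eq:thin}
	\text{for each null set $Q\subseteq E$, almost every $c$ has $c_j\notin Q$ for all $j\neq0$.}
\end{equation}
Indeed, a map with bounded fibres pulls back null sets to null sets. Conversely, the elements $y$ with infinite $T_L(V,y)$ form a null set.

The elements that are near on a null set of axes form a null subset of $E$. So at a thin vertex, almost every axis has no private element that is near on an axis from a given null set.

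For a flag $(V,a)$ of a thin vertex, let $g(V,a)$ be the number of pairs $(b,y)$ such that, for some $i>0$,
\begin{equation}\label{eq:ghost}
	y=a_i=b_{-i}\qquad\text{and}\qquad\{a_1,\dots,a_{i-1}\}=\{b_{-1},\dots,b_{-i+1}\}.
\end{equation}
By the triangle rule, this says that $V-a+y$ lies above $V$, that $V-b+y$ lies below $V$, and that only members of $P(V)$ cross the segment joining these two vertices. Let $\bar g(V)\in[0,\infty]$ be the integral of $g(V,a)$ over $a\in V$. By~\eqref{eq:thin} and the preceding paragraph, thinness and $\bar g$ depend only on almost all chains. So by Lemma~\ref{lem:persist}(i), both are preserved by $S$.

Consider the flags of thin vertices that fail one of the almost-everywhere statements made so far. They form a null set. We call a flag of a thin vertex {\em regular} if this null set cannot be reached from it by finitely many operations of the following two kinds:
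\begin{itemize}
	\item apply $S$ or $S^{-1}$;
	\item pass from $(V,c)$ to $(V,d)$, where some $c_j$ with $j\ne0$ is near on the axis $d$.
\end{itemize}
The preimage of a null set under either operation is null. So almost all flags of thin vertices are regular, and regularity is preserved by both operations.

\subsection{A lower bound on $\bar g$}

Let $(V,c)$ be regular, and write $V_j=V-c+c_j$. For $i<k$, we say that $z\in V-c$ {\em straddles} $(i,k)$ if $c_k$ is in the upper half of the chain of $z$ at $V_i$, and $c_i$ is in the lower half of the chain of $z$ at $V_k$.

\begin{lemma}\label{lem:straddle}
	If $z$ straddles $(i,k)$ and $i<j<k$, then $z$ straddles $(i,j)$ or $(j,k)$.
\end{lemma}

\begin{proof}
	In the plane $V-c-z$, the pseudolines $z,c_i,c_k$ form a triangle with finite sides, and $c_j$ crosses its side on $z$ at $V_j$. So $c_j$ crosses another side as well. By the triangle rule, $c_i$ or $c_k$ is near on the axis $z$ of $V_j$. Hence $(V_j,z)$ is regular, as are $(V_i,z)$ and $(V_k,z)$.

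	Choose $u\in P(V)$ above $V_k$. It crosses each of $z,c_i,c_j,c_k$ at finite distance, in the upward direction. Stretch these five pseudolines together with the one at infinity, and choose affine coordinates in which $z$ is vertical and $u$ is horizontal and above $V_k$. The upward directions on $z,c_i,c_j,c_k$ are then the directions of increasing height. We may assume that $c_i\cap c_k$ is to the left of $z$. So $c_i$ rises to the left and $c_k$ falls to the left.

	If $c_j$ rises to the left, then it meets $c_k$ at a height between those of $V_j$ and $V_k$. This crossing lies on the finite segment of $c_j$ between $V_j$ and $u$, so it is local, and $z$ straddles $(j,k)$. If $c_j$ falls to the left, then it meets $c_i$ at a height between those of $V_i$ and $V_j$. This crossing lies on $c_i$ between $V_i$ and $u$, and $z$ straddles $(i,j)$.
\end{proof}

\begin{lemma}\label{lem:ghosts}
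	Almost every thin vertex satisfies $\bar g(V)\ge\lambda$.
\end{lemma}

\begin{proof}
	Suppose that for some $\gamma<\lambda$, the thin vertices with $\bar g\le\gamma$ have positive measure. Their flags form an $S$-invariant set, and we take expectations over this set. Let $q_j(V,c)$ be the number of $z$ that straddle $(0,j)$.

	If $z$ straddles $(0,1)$, then the pair $(b,y)=(c_1,z)$ is counted by $g(V-z+c_1,c)$. This correspondence is injective, so $\E q_1\le\E g\le\gamma$ by transport. By Lemma~\ref{lem:straddle} and induction, each $z$ that straddles $(0,j)$ straddles $(i,i+1)$ for some $0\le i<j$. As $S$ preserves measure,
	\begin{equation}\label{eq:qupper}
		\E q_j\le j\gamma .
	\end{equation}

	Fix $k$, and let $T(y)$ be the number of $d\in V$ with $y\in\{d_1,\dots,d_k\}$. Choose $j$ uniformly from $\{1,\dots,k\}$. For given $V$, the map $(c,j)\mapsto c_j$ sends $k(r-1)$ pairs to a set of $s+1$ elements, and $T$ is the size of its fibres. Hence $\E[1/T(c_j)]\le1/(k\lambda)$, and $\E T(c_j)\ge k\lambda$ by Jensen's inequality.

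	Suppose that $y=c_j=d_l$ with $c\ne d$ and $1\le j,l\le k$. The vertices $V-c+y$ and $V-d+y$ are at finite distance on the line $V-c-d+y$, and neither $c$ nor $d$ is in $P(V)$. If the second vertex is below the first, then $d$ straddles $(0,j)$ on the axis $c$. Otherwise $c$ straddles $(0,l)$ on the axis $d$. By transport and~\eqref{eq:qupper},
	\begin{equation*}
		\frac{k(k\lambda-1)}2\le\sum_{j=1}^k\E q_j\le\frac{k(k+1)}2\gamma .
	\end{equation*}
	This is false for large $k$.
\end{proof}

\section{A packing bound}\label{sec:packing}

\begin{theorem}\label{thm:packing}
	Fix $\kappa>0$ and $D$, and let $\kappa n\le r\le(1-\kappa)n$. Let $\chi$ be a uniform chirotope, and let $R$ be a family of $r$-sets of maximum degree at most $D$. Suppose that the members of $R$ contain, in total, $o(nN)$ pairs that are not tight. Then $|R|\le(1+o(1))N/n$.
\end{theorem}

To prove this, take an ultraproduct of a sequence of counterexamples, and let
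\begin{equation*}
	\alpha=\lim\frac{r|R|}{\binom n{r-1}}=\lim\frac{s|R|}{N}.
\end{equation*}
Then $1/(1+\lambda)<\alpha\le D+1$. So for almost every $Y\in R$, almost every pair in $Y$ is tight. The map $(Y,u)\mapsto Y-u$ has bounded fibres, so it pulls back null sets of vertices to null sets. There are $\Theta(r|R|)$ vertices and $\Theta(r^2|R|)$ flags.

\subsection{The vertices covered by $R$}

\begin{lemma}\label{lem:layered}
	For almost all $Y\in R$ and $u\in Y$, the vertex $Y-u$ is layered.
\end{lemma}

\begin{proof}
	We first show that for almost every $Y$ there is no $e\notin Y$ that is at finite distance from $a$ and $c$ on the line $Y-a-c$ for a set of pairs $\{a,c\}$ of positive measure. Otherwise there is a finite $L$ such that, for a positive fraction of the $Y$, some $e$ is within distance $L$ of both $a$ and $c$ for at least $r^2/L$ pairs. These pairs form a graph on $Y$. Pass to a subgraph with at least $r^2/(2L)$ edges and minimum degree at least $r/(2L)$.

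	Let $ac$ be an edge of the subgraph, and put $X=Y-a-c+e$. If $dc$ is another edge, then the triangle rule in the plane $Y-a-c-d$ shows that $a$ is within distance $2L$ of $X$ on its axis $d$. The same holds with $a$ and $c$ interchanged. By~\eqref{eq:popular}, each vertex $X$ allows only a bounded number of pairs $(a,c)$. The set $X+a+c$ contains at most $D+1$ members of $R$. So there are $O(r|R|)$ tuples $(Y,e,a,c)$, whereas we found $\Omega(r^2|R|)$. This is a contradiction.

	Now let $V=Y-u$. Almost all pairs $\{u,c\}$ are tight, so $u\in P(V)$, and $u$ crosses $c$ and $d$ locally in almost every $\Pi(V,c,d)$. Let $e\in P(V)-u$. The pseudoline $u$ is the line $Y-c-d$, so by the first part $e$ does not cross $u$ locally, for almost all $(c,d)$. If $e$ is near on the axis $c$, it is therefore parallel to $u$, and by Lemma~\ref{lem:classes} it is near on the axis $d$ too. As $e$ is popular, it follows that $e$ is near on almost every axis, and is parallel to $u$ in almost every $\Pi(V,c,d)$.
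\end{proof}

\begin{lemma}\label{lem:thin}
	For almost all $Y\in R$ and $u\in Y$, the vertex $Y-u$ is thin.
\end{lemma}

\begin{proof}
	Suppose not, and write $V=Y-u$. For each $V$, the elements $y$ with $T_{2L}(V,y)>\Lambda T_L(V,y)$ contribute at most $4Lr/\Lambda$ to $\sum_yT_L(V,y)$. Using this and Lemma~\ref{lem:persist}, we find finite $L$ and $\Lambda$, and an internal set $\mathcal S$ of $\Omega(r^2|R|)$ tuples $(Y,u,c,y)$, such that
	\begin{itemize}
		\item $y$ is within distance $L$ of $V$ on the axis $c$;
		\item $T_L(V,y)$ is infinite, and $T_{2L}(V,y)\le\Lambda T_L(V,y)$; and
		\item $W=V-c+y$ is layered, and $u\in P(W)$.
	\end{itemize}
	Choose a tuple uniformly from $\mathcal S$, and then choose $d\neq c$ uniformly among the axes counted by $T_L(V,y)$.

	We claim that the flag $(W,d)$ has bounded density. Given $(W,d)$, there are at most $4L$ choices for $c$, as $c$ is within distance $2L$ of $d$ on the line $W-d$ by the triangle rule. There are then at most $T_L(W,c)$ choices for $y$, and at most $D+1$ for $(Y,u)$. The triangle rule also gives $T_L(W,c)\le T_{2L}(V,y)\le\Lambda T_L(V,y)$. So each of these choices has probability at most $2\Lambda/(|\mathcal S|\,T_L(W,c))$, which proves the claim.

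	Consequently $u$ is almost surely near on the axis $d$ of $W$. So for some finite $M$, with probability at least $1/2$, both $c$ and $d$ are within distance $M$ of $u$ on the line $K=W-d$. As $T_L(V,y)$ is infinite throughout $\mathcal S$, the number of tuples $(Y,u,c,y,d)$ with this property exceeds every finite multiple of $r^2|R|$. But there are $O(r^2|R|)$ choices for $(K,u,c,d)$, and $K+u+c+d=Y+y$ contains at most $D+1$ members of $R$. This is a contradiction.
\end{proof}

\subsection{Counting flags}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
	We normalise cardinalities by the number of flags, and map two families of tuples into the set of flags. For a flag $(X,u)$, let $Z(X,u)$ be obtained from $X$ by adding the member of $P(X)$ that is nearest to $u$ on the axis $u$ in each of the two directions, when these exist.

	The first family consists of the triples $(Y,a,u)$ with $Y\in R$ and $\{a,u\}$ tight. It has measure $\alpha$. We send $(Y,a,u)$ to the flag $(Y-a,u)$. For each $Y$, at most $D$ of the vertices $Y-a$ lie in another member of $R$. So after discarding a null set the map is injective, $a\in P(Y-a)$, and $Y\subseteq Z(Y-a,u)$.

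	The second family consists of the tuples $(Y,u,a,b,y)$ in which $V=Y-u$ is oriented with $u$ above it, the flag $(V,a)$ is regular, $\{a,u\}$ is tight, and~\eqref{eq:ghost} holds. By Lemmas~\ref{lem:ghosts} and~\ref{lem:thin}, it has measure at least $\alpha\lambda$. For each $Y$, there are at most $D$ elements $y$ such that $Y+y$ contains another member of $R$. By~\eqref{eq:thin}, we lose only a null set by excluding these $y$. We send $(Y,u,a,b,y)$ to the flag $(X,u)$, where $X=Y-a-b+y$.

	We claim that $Z(X,u)=Y+y$. Consider the triangle with vertices $V$, $V-a+y$, and $V-b+y$. The element $u$ crosses the side from $V$ to $V-a+y$, as it is the first element above $V$ on the axis $a$. It does not cross the side from $V$ to $V-b+y$, which goes downward. So $u$ lies between $a$ and $b$ on the third side, which is on the line $X-u$. By~\eqref{eq:ghost}, all elements between $a$ and $b$ belong to $P(V)$. Lemma~\ref{lem:persist}(ii), applied to the regular flag $(V-a+y,b)$, shows that $a,b\in P(X)$ and that $P(X)\cap P(V)=\emptyset$. Hence $Z(X,u)=X+a+b=Y+y$.

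	As $Y$ is the only member of $R$ in $Z(X,u)$, the flag determines $Y$, $y$, and $\{a,b\}$. It also determines $a$, as the one of these two axes on which $y$ is above $V$. So the second map is injective. Its image is disjoint from that of the first map, since $X\not\subseteq Y$. Therefore $\alpha+\alpha\lambda\le1$, a contradiction.
\end{proof}

\thmorchard*

\begin{proof}
	The lower bound follows from Lemma~\ref{lem:lower}. The circuit-hyperplanes form a stable set, which meets each clique at most once. So there are at most $N/(\max\{r,s\}+1)$ of them. This is at most $N/((1-\kappa)n)$ if $\min\{r,s\}\le\kappa n$. For the other ranks, let $Y$ be a circuit-hyperplane. Then $A_Y$ has no zeros, and by (M1) its rows are equal up to sign. So all pairs in $Y$ are tight in a perturbation, and Theorem~\ref{thm:packing} applies. Finally, let $\kappa\to0$.
\end{proof}

\section{Describing oriented matroids}\label{sec:encoding}

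Throughout this section, $\kappa n\le r\le(1-\kappa)n$, and implied constants may depend on $\kappa$. A {\em short description} of the members of a family is a map from that family to a set of size $2^{o(N/n)}$.

\subsection{The nonbases}

The first step is the method of Kleitman and Winston~\cite{KleitmanWinston} combined with local covers, as used for matroids in~\cite{BPvdP2015,PvdP2015}. We include the proof of the form we need.

\begin{lemma}\label{lem:zeros}
	Suppose that $N\ge2^n/n^2$. Matroids of rank $r$ on $E$ have short descriptions, each of which determines a family $A$ and the nonbases outside $A$. Here $|A|\le2N/s$, the family $A$ has maximum degree less than $\sqrt n$, and each member of $A$ has fewer than $n^{6/5}$ nonbases among its neighbours.
\end{lemma}

\begin{proof}
	Start with all $r$-sets in $A$. While $A$ has maximum degree at least $\sqrt n$, take the first member $Y$ of maximum degree. If $Y$ is a basis, remove it from $A$. Otherwise put $Y$ in a family $S_1$, and remove it and its neighbours from $A$. The process can be replayed from $S_1$.

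	By convexity, applied to the cliques of the $(r-1)$-sets, $A$ has average degree at least $r((s+1)|A|/N-1)$. This is at least $rs|A|/(2N)$ as long as $|A|\ge2N/s$. So $|A|$ drops below $2N/s$ after $O(Nn^{-2}\log n)$ additions to $S_1$, and there are $O(Nn^{-3/2})$ additions after that.

	Next, choose a family $S_2$ of nonbases that contains a neighbour of each $r$-set having at least $n^{6/5}$ nonbases as neighbours. We can take $|S_2|=O(Nn^{-6/5}\log n)$: select each nonbasis with probability $2n^{-6/5}\log n$, and add one neighbour for each set that was missed. Remove all neighbours of $S_2$ from $A$.

	For each $Y\in S_1\cup S_2$, put $\cl(Y)$ and a circuit $C\subseteq Y$ on a list, each with its rank. A neighbour $Y'$ of $Y$ is a nonbasis if and only if $|Y'\cap F|$ exceeds the rank of $F$ for some listed $F$. Indeed, if $Y$ has rank less than $r-1$, then $F=\cl(Y)$ serves. Otherwise a dependent neighbour lies in $\cl(Y)$ or contains $C$.

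	The description consists of $S_1$, $S_2$, and the unordered list. These are sets of $O(Nn^{-6/5}\log n)$ items out of at most $(n+1)2^n=O(n^3N)$, so they take $O(Nn^{-6/5}\log^2n)$ bits.
\end{proof}

\subsection{The signs}

Let $m=\lceil n^{3/4}\rceil$. In a uniform chirotope, call $Y$ {\em nearly simplicial} if $A_Y$ differs from a sign matrix of rank one in at most $4m$ entries. All pairs in such a set $Y$ are tight, except those that meet one of at most $4m$ {\em exceptional} rows.

\begin{lemma}\label{lem:signs}
	Uniform chirotopes of rank $r$ on $E$ have short descriptions, each of which determines a family $U$ of nearly simplicial sets and the signs outside $U$.
\end{lemma}

\begin{proof}
	A {\em witness} for $Y$ is a $2\times2$ submatrix of $A_Y$ whose entries have product $-1$. Suppose that $Y$ does not have $m$ witnesses with pairwise disjoint entries. Then at most $4m$ entries meet all witnesses. Some row and some column avoid these entries, and all other entries agree with the rank one matrix that this row and column define. So $Y$ is nearly simplicial.

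	Select each line $K$ independently with probability $n^{-21/10}$, and record $K$ and the signs of all $r$-sets containing it. This takes $O(n\log n)$ bits for each line, as the contraction has rank 2.

	Suppose that $Y$ has $m$ disjoint witnesses. For each of them, (M2) determines $\chi(Y)$ from five other $r$-sets. To each of these $5m$ sets, assign the lines obtained from it by deleting two elements of $Y$ that index no row of the $m$ witnesses. These families of lines are pairwise disjoint, and each has $\Omega(n^2)$ members. So the probability that no witness has all five signs recorded is at most $(1-\Omega(n^{-1/2}))^m=\exp(-\Omega(n^{1/4}))$.

	Hence there is a selection of $O(Nn^{-21/10})$ lines for which at most $N/n^3$ such sets $Y$ have no fully recorded witness. List these sets with their signs. Let $U$ consist of the $r$-sets that are not listed and have no fully recorded witness. The description takes $O(Nn^{-11/10}\log n)$ bits.
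\end{proof}

\begin{lemma}\label{lem:U}
	In Lemma~\ref{lem:signs}, $|U|=O(N/n)$, and each clique contains $O(m)$ members of $U$. For any two neighbours in $U$, one of the four pairs of signs occurs in no uniform chirotope with the given description.
\end{lemma}

\begin{proof}
	The number of tight pairs in all $r$-sets is $(s+2)\binom n{r-2}=O(nN)$, and each member of $U$ has $\Omega(n^2)$ of them. This proves the first statement.

	Let $Z$ be an $(r+1)$-set, and suppose that $Z-x\in U$ for $k$ elements $x$. Any three of these, $x,y,z$, include two that are not consecutive on the line $Z-x-y-z$, say $y$ and $z$. Then $y$ or $z$ is an exceptional row of $Z-x$. So $\binom k3\le4mk^2$, and $k=O(m)$. Duality transposes the matrices $A_Y$, up to the signs of rows and columns, so the same bound holds for the other cliques.

	Finally, let $X+a,X+e\in U$. By the bound on cliques, we can choose $b\in X$ such that $K+a+e\notin U$, where $K=X-b$. We can then choose $f$ such that none of $K+a+f$, $K+b+f$, $K+e+f$ is in $U$. One of the pairs of signs for $K+a+b$ and $K+b+e$ makes the three terms in~\eqref{eq:GP} equal.
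\end{proof}

\subsection{A bound on the number of oriented matroids}

For a class of chirotopes, the {\em domain} of an $r$-set is the set of values that it takes in the class. The $r$-set is {\em free} if its domain has more than one member.

\begin{lemma}\label{lem:classes2}
	Let $\varepsilon>0$, and let $n$ be sufficiently large. The uniform chirotopes of rank $r$ on $E$ can be partitioned into at most $2^{\varepsilon N/n}$ classes, each with at most $(1+\varepsilon)N/n$ free sets. If $N\ge2^n/n^2$, the same holds for all chirotopes of rank $r$ on $E$.
\end{lemma}

\begin{proof}
	Choose a perturbation $\chi'$ of each $\chi$. Classify $\chi$ by the description of its matroid from Lemma~\ref{lem:zeros} and the description of $\chi'$ from Lemma~\ref{lem:signs}. In the uniform case, omit the first description and put $A=\emptyset$. In each class the free sets lie in $B=A\cup U$. We have $|B|=O(N/n)$, and each clique contains $o(n)$ members of $B$. A free set lies in $A$ if its domain contains $0$, and in $U$ otherwise.

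	Let $D$ be a large constant. We refine each class by the following tests, for as long as one of them applies. We always use the first one that applies, and we update the domains after each test.
	\begin{enumerate}[(i)]
		\item If a free set $Y$ has $0$ in its domain and has at least $D$ free neighbours, test whether $\chi(Y)=0$. A positive answer determines all neighbours of $Y$. Indeed, $A_Y$ has fewer than $n^{6/5}$ zeros. So for any entry $(a,e)$ we can choose $b$ and $f$ such that the entries $(a,f)$, $(b,e)$, $(b,f)$ lie outside $B$ and the last is nonzero, and then apply (M1).
		\item If $Y$ and at least $D$ of its neighbours have domain $\{-1,1\}$, then $\chi=\chi'$ on these sets. By Lemma~\ref{lem:U}, one of the two values of $\chi(Y)$ determines at least $D/2$ of these neighbours. Test whether $\chi(Y)$ has this value.
	\end{enumerate}
	Every answer shrinks a domain, so the process ends. There are at most $2|B|/D$ positive answers, and the set of these answers determines the whole process. At the end, the free sets span at most $D|B|$ edges. We refine once more, by the values on the at most $2|B|/D$ free sets that have more than $D^2$ free neighbours. In total each class is split into at most $2^{O(|B|\log D/D)}$ parts. For large $D$ this gives the required number of classes.

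	Let $R$ be the family of free sets of a final class. It has maximum degree at most $D^2$. Fix $\chi$ in the class. By Theorem~\ref{thm:packing}, it suffices to show that the members of $R$ contain $o(nN)$ pairs that are not tight in $\chi'$. The members of $U$ contribute $o(n^2)$ pairs each, so we consider a set $Y\in R$ with $0$ in its domain.

	All but $o(n)$ rows of $A_Y$ contain no free set and at most $\sqrt n$ zeros. Let $a$ and $b$ be two such rows, and put $K=Y-a-b$. These rows are the same throughout the class, and some member of the class vanishes on $Y$. By (M1), the rows are equal up to sign.

	Let $e$ be a column in which both rows vanish. In a member of the class that does not vanish on $Y$, the element $e$ is a loop after contracting $K$. So $\chi(K+e+f)=0$ for all but at most $D^2+1$ elements $f$. Then $e$ cannot be parallel to $a$ in the matroid of $\chi/K$, so it is a loop there too.

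	We conclude that $\chi/K$ has at most $\sqrt n$ loops, and that on the line $K$ of $\chi'$ one of the arcs between $a$ and $b$ contains only such loops. On a given line, at most $\sqrt n$ pairs of this kind fail to be consecutive. Summing over the lines gives $O(\sqrt nN)=o(nN)$ pairs, as required.
\end{proof}

\thmrank*

\begin{proof}
	Lemma~\ref{lem:lower} gives at least $2^{N/n}$ uniform chirotopes, and Lemma~\ref{lem:classes2} shows that there are at most $2^{(1+2\varepsilon)N/n}$. Each oriented matroid has two chirotopes.
\end{proof}

\thmmain*

\begin{proof}
	For $r=\lfloor n/2\rfloor$, Lemma~\ref{lem:lower} gives at least $3^{N/n}$ chirotopes. At least $2^{N/n}$ of them are uniform, and they have at least $2^{N/n}$ different supports. This proves the lower bounds.

	The ranks with $\binom nr<2^n/n^2$ contribute at most $(n+1)3^{2^n/n^2}$ chirotopes. This is negligible, as $2^n/n^2=o\bigl(\frac1n\midbin\bigr)$. All other ranks satisfy $r\sim n/2$, so Lemma~\ref{lem:classes2} applies to them. A class with $k$ free sets contains at most $3^k$ chirotopes, at most $2^k$ uniform chirotopes, and at most $2^k$ supports. Sum over the classes and the ranks, and let $\varepsilon\to0$.
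\end{proof}

\section{Closing remarks}\label{sec:closing}

\subsection{Comparing $\mor(n)$ and $m(n)$}

Our results do not narrow the gap in~\eqref{eq:matroids}. The packing bound uses the cyclic orders on lines at every step, and an arbitrary matroid has no such orders. Theorem~\ref{thm:main} does show that the lower bound in~\eqref{eq:matroids} cannot be improved by a constant factor using orientable matroids. Likewise, by Theorem~\ref{thm:orchard}, a constant weight code of large length that beats the Graham--Sloane bound by a constant factor defines a non-orientable sparse paving matroid.

\subsection{Other ranks and error terms}

We expect that the logarithm of the number of all oriented matroids of rank $r$ is asymptotic to $\frac{\log3}{n}\binom nr$ throughout the range of Theorem~\ref{thm:rank}. We have proved this only when $\binom nr\ge2^n/n^2$. The restriction comes from the cost of the list in Lemma~\ref{lem:zeros}.

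The proof of Theorem~\ref{thm:packing} gives no rate of convergence. It would be interesting to know whether the error term in Theorem~\ref{thm:orchard} is bounded by a negative power of $n$.

\end{document}
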